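\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\HH}{{\rm HH}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\ot}{\otimes}

\title[Hochschild cohomology and rigid algebras]
{Hochschild cohomology and rigid algebras in characteristic zero}
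\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite dimensional associative algebras over $\CC$ that have
no nontrivial formal deformation although their second Hochschild
cohomology is nonzero. This settles the characteristic zero case of a
question left open by Gerstenhaber and Schack. The examples are skew group
algebras $\Lambda(V)\# G$, found by expressing Hochschild cohomology
through semi-invariants of centralizers. The first of them is a symmetric
Hopf algebra of dimension $3840$. We then determine exactly which rings
occur as miniversal deformation rings of finite dimensional complex
algebras. In particular, every Artinian local algebra defined over
$\overline{\QQ}$ is the deformation ring of a rigid symmetric algebra.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

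Gerstenhaber \cite{Gerstenhaber} proved in 1964 that an associative algebra
$A$ with $\HH^2(A)=0$ is rigid, meaning that all of its formal deformations
are trivial. The converse asks whether a nonzero cohomology class always
signals that the algebra can be deformed. For Lie algebras, Richardson
\cite{Richardson} soon showed that it does not. For associative algebras,
Gerstenhaber and Schack \cite{GerstenhaberSchack} found counterexamples in
1986, but only in positive characteristic. Their algebras are incidence
algebras of posets, and the obstruction to deforming them is a Bockstein
homomorphism, which has no counterpart over $\CC$. This left the following
question:
\begin{quote}
{\em Must a rigid associative algebra over a field of characteristic zero
satisfy $\HH^2(A)=0$?}
\end{quote}
The question is recorded as open in Giaquinto's survey \cite{Giaquinto},
and we know of no later solution. For algebras of dimension $d$ it has a
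geometric form: Is the scheme $\Alg_d$ of associative multiplications,
studied by Gabriel \cite{Gabriel}, reduced along each of its open orbits?

In this article we show that the answer is no. Our method comes from the
work of Shepler and Witherspoon \cite{SheplerWitherspoon} on graded Hecke
algebras. Building on Farinati \cite{Farinati} and on Ginzburg and Kaledin
\cite{GinzburgKaledin}, they wrote $\HH^2(S(V)\# G)$ as a sum over
conjugacy classes. The summand for $g$ is a space of semi-invariants of the
centralizer of $g$, taken with respect to a determinant character that they
called the Hochschild character. They used this description to list the
deformations of a certain type that a given group allows. We use it to
design a group. We start from one obstructed cocycle on an exterior algebra
and choose $G$ so that this cocycle is invariant while all other
semi-invariants vanish. The outcome is an infinite family of finite
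dimensional Hopf algebras $\Lambda(V)\# G$ that are rigid as algebras and
have $\HH^2\cong\CC$ (Theorem \ref{main}). A similar use of finite groups
appears in the construction by Bauer and Pignatelli \cite{BauerPignatelli}
of compact complex manifolds that are rigid but not infinitesimally rigid.

The miniversal deformation ring of each of these algebras is
$\CC[s]/(s^2)$, and one may ask what other rings are possible. We show,
over any field, that every completed local ring of a scheme of finite type
over $\ZZ$, taken after base change to that field, occurs in each of two
classes:
\begin{itemize}
\item[(1)] algebras with acyclic quiver and $\rad^4=0$
(Theorem \ref{triangular}), and
\item[(2)] symmetric algebras (Theorem \ref{symmetric}).
\end{itemize}
Over $\CC$ no other rings occur (Corollary \ref{classification}). This
second construction is independent of the first. It combines incidence
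algebras with the configurations of points and lines that underlie the
universality theorems of Mn\"ev \cite{Mnev} and of Kapovich and Millson
\cite{KapovichMillson}. Vakil \cite{Vakil} used such configurations to
show that many moduli spaces have all singularities up to smooth factors,
and Jelisiejew \cite{Jelisiejew} obtained a version up to retraction for
finite commutative algebras. A smooth factor destroys rigidity, so it
matters here that we obtain the prescribed ring itself.

In Section \ref{exterior} we express the Hochschild cohomology of
$\Lambda(V)\# G$ in terms of semi-invariants. We compute these in degree 2
for our groups in Section \ref{degree2} and find the obstruction in Section
\ref{rigid}. Sections \ref{configurations} and \ref{trivialextensions}
treat cases (1) and (2).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Terminology and notation}

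Let $k$ be a field and $A$ a unital associative $k$-algebra of finite
dimension $d$. We take $k=\CC$ in Sections \ref{exterior}--\ref{rigid}.
The {\bf Hochschild cohomology} of $A$ with coefficients in a bimodule $M$
is $\HH^n(A,M)=\Ext^n_{A^e}(A,M)$, where $A^e=A\ot A^{op}$. We write
$\HH^n(A)$ when $M=A$. The algebra $A$ is {\bf symmetric} if it has a
linear form $\tau$ for which $(a,b)\mapsto\tau(ab)$ is symmetric and
nondegenerate.

Throughout, $S$ denotes a commutative Artinian local $k$-algebra with
residue field $k$. A {\bf deformation} of $A$ over $S$ is an associative
$S$-bilinear product on $A\ot S$ that reduces to the product of $A$. Such a
product automatically has a unit. Isomorphisms of deformations are required
to reduce to the identity of $A$, and $\Def_A(S)$ is the set of isomorphism
classes. Deformations over $k[[t]]$ are defined in the same way, and $A$ is
{\bf rigid} if they are all trivial.

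We use the following standard facts \cite{Gerstenhaber,Schlessinger}. The
tangent space of $\Def_A$ is $\HH^2(A)$. Let $S'\to S$ be a surjection
with one dimensional kernel. If a deformation over $S$ is lifted to a
bilinear product over $S'$, the associator of the lift is a Hochschild
3-cocycle. An associative lift exists if and only if this cocycle is a
coboundary, and two associative lifts differ by a 2-cocycle. The functor
$\Def_A$ has a hull $R_A$, which we call the {\bf deformation ring} of $A$.
It is the complete local Noetherian $k$-algebra, unique up to isomorphism,
that admits a smooth morphism $\Hom(R_A,-)\to\Def_A$ which is bijective on
tangent spaces. In particular, $R_A=k$ if and only if $\HH^2(A)=0$.

Let $\Alg_d$ be the scheme of associative products on $k^d$ that have a
unit. A choice of basis makes $A$ a point of $\Alg_d$, and its isomorphism
class is a $\GL_d$-orbit. The completed local ring at this point
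pro-represents deformations before passing to isomorphism classes. Its
tangent space is the space of 2-cocycles, and so
\begin{equation}\label{localring}
  \widehat{\mathcal O}_{\Alg_d,A}\cong R_A[[z_1,\ldots,z_b]],
  \qquad b=d^2-\dim\Der(A),
\end{equation}
where $b$ is the dimension of the space of 2-coboundaries. The next lemma
is well known (cf.\ \cite{GerstenhaberSchack}).

\begin{lemma}\label{rigidity}
For $k=\CC$, the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is rigid;
\item[(ii)] the orbit of $A$ is open in $\Alg_d$;
\item[(iii)] $R_A$ is Artinian.
\end{itemize}
\end{lemma}

\begin{proof}
The automorphism group of $A$ has Lie algebra $\Der(A)$, so the orbit has
dimension $b$. Every irreducible component through $A$ contains the orbit.
Hence the orbit is open exactly when $\Alg_d$ has dimension $b$ at $A$, and
(\ref{localring}) shows that (ii) and (iii) are equivalent.

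If the orbit is open, a $\CC[[t]]$-point of $\Alg_d$ through $A$ factors
through the orbit, because $\CC[[t]]$ is reduced. It lifts along the smooth
orbit map to an element of $\GL_d(\CC[[t]])$ congruent to the identity,
which trivializes the deformation. If the orbit is not open, some curve
through $A$ has its generic point outside the orbit, and a formal branch of
this curve is a nontrivial deformation.
\end{proof}

Now let $G\leq\GL(V)$ be a finite group, where $V$ is a finite dimensional
complex vector space with basis $\{v_j\}$ and dual basis $\{x_j\}$. We
write $\Lambda=\Lambda(V)$ for the exterior algebra and omit wedge symbols.
The {\bf skew group algebra} $\Lambda\# G$ is
$\bigoplus_{g\in G}\Lambda\overline g$ with product
$(a\overline g)(b\overline h)=a\,g(b)\,\overline{gh}$.

For $g\in G$, let $Z(g)$ be its centralizer and $V^g$ its fixed space. Then
$V=V^g\oplus(1-g)V$, and $Z(g)$ preserves both summands. Following
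\cite{SheplerWitherspoon}, the {\bf Hochschild character} of $g$ is
\begin{equation}\label{character}
  \chi_g(h)=\det\bigl(h|_{(1-g)V}\bigr)\qquad(h\in Z(g)).
\end{equation}
Given a $Z(g)$-module $M$ and a linear character $\chi$, we write $M^\chi$
for the space of {\bf semi-invariants}, that is, the subspace on which
$Z(g)$ acts through $\chi$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hochschild cohomology of $\Lambda(V)\# G$}\label{exterior}

The following theorem is the exterior analogue of
\cite[Theorem 3.1]{SheplerWitherspoon}. Grimley \cite{Grimley} has made
related computations for diagonal actions on quantum complete
intersections. We give the proof, since we will need the complex that
appears in it.

\begin{thm}\label{decomposition}
Let $G\leq\GL(V)$ be a finite group containing $-I$, and let $\mathcal C$
be a set of representatives of its conjugacy classes. Then
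$\HH^n(\Lambda(V)\# G)\cong\bigoplus_{g\in\mathcal C}\HH^n(g)$, where
\begin{equation}\label{sector}
  \HH^n(g)=\bigoplus_{j\,\equiv\, n+\codim V^g\ ({\rm mod}\ 2)}
  \Bigl(S^n\bigl((V^g)^*\bigr)\ot\Lambda^j(V^g)\Bigr)^{\chi_g^{-1}}.
\end{equation}
\end{thm}

\begin{proof}
Since $|G|$ is invertible, restriction of cochains to $\Lambda$ gives
$$
  \HH^n(\Lambda\# G)\cong\HH^n(\Lambda,\Lambda\# G)^G
  \cong\bigoplus_{g\in\mathcal C}\HH^n(\Lambda,\Lambda\overline g)^{Z(g)}
$$
(see \cite[Cor.\ 3.4]{Stefan}). Let $\Gamma^nV\subset V^{\ot n}$ be the
space of symmetric tensors, whose dual is $S^n(V^*)$. The Koszul resolution
of $\Lambda$ is the subcomplex $\Lambda\ot\Gamma^nV\ot\Lambda$ of the bar
resolution. Thus restriction of cochains to symmetric tensors is a
$Z(g)$-equivariant quasi-isomorphism onto the complex with terms
$S^n(V^*)\ot\Lambda\overline g$. Only the two outer terms of the Hochschild
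differential survive on symmetric tensors. For $f\in S^n(V^*)$ and
$a\in\Lambda^l(V)$, they give
\begin{equation}\label{differential}
  \delta(f\ot a\overline g)=\sum_j x_jf\ot
  \bigl(v_j-(-1)^{l-n}g(v_j)\bigr)a\,\overline g .
\end{equation}

Call $l-n$ the {\bf weight} of $f\ot a\overline g$. The differential
preserves weight. The element $-I\in Z(g)$ acts by $-1$ in odd weight, so
only even weights contribute. There $\delta$ is left multiplication by
$\theta=\sum_j x_j\ot(1-g)v_j$.

Choose the $v_j$ to be eigenvectors of $g$, with $v_1,\ldots,v_c$ spanning
$(1-g)V$. The complex $S(V^*)\ot\Lambda$ with differential $\theta$ is then
a tensor product. One factor is $S((V^g)^*)\ot\Lambda(V^g)$ with zero
differential. The others are the complexes $\CC[x_j]\to\CC[x_j]v_j$ for
$j\leq c$, in which the map is multiplication by a nonzero multiple of
$x_j\ot v_j$. Each of these has cohomology $\CC v_j$. The total cohomology
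is therefore
$$
  S\bigl((V^g)^*\bigr)\ot\Lambda(V^g)\ot\CC\,v_1\cdots v_c .
$$
The group $Z(g)$ acts on the last factor by $\chi_g$. Taking invariants of
even weight gives (\ref{sector}).
\end{proof}

\begin{remark}\label{nocoboundaries}
For $g=1$, the differential (\ref{differential}) vanishes in even weight.
Hence every $G$-equivariant map $\pi:\Gamma^2V\to\Lambda^2(V)$ is exactly
the restriction of some Hochschild 2-cocycle
$\mu:\Lambda\ot\Lambda\to\Lambda$. By averaging and taking a homogeneous
component, we may choose $\mu$ to be $G$-equivariant and degree preserving.
The corresponding class in $\HH^2(\Lambda\# G)$ is represented by
\begin{equation}\label{extendedcocycle}
  (a\overline g,\,b\overline h)\longmapsto\mu(a,g(b))\,\overline{gh}.
\end{equation}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hochschild cohomology in degree 2 for a family of monomial groups}
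\label{degree2}

Let $U=\CC^4$ have basis $v_1,\ldots,v_4$. Let $i=\sqrt{-1}$, let $\zeta$
be a primitive 15th root of unity, and put
$J=\left(\begin{smallmatrix}0&i\\1&0\end{smallmatrix}\right)$. Define
$G_1\leq\GL(U)$ to be the group generated by
\begin{equation}\label{generators}
  \alpha=\diag(\zeta,\zeta^{-1},\zeta^4,\zeta^{-4}),\qquad
  \beta=\begin{pmatrix}J&0\\0&J^{-1}\end{pmatrix},\qquad
  \gamma=\begin{pmatrix}0&-I_2\\I_2&0\end{pmatrix}.
\end{equation}
It is one of the groups with periodic cohomology considered by Milnor
\cite{Milnor}.

\begin{lemma}\label{free}
The group $G_1$ has order $240$, contains $-I$, and lies in ${\rm SL}(U)$.
It acts irreducibly on $U$ and freely on $U\setminus\{0\}$.
\end{lemma}

\begin{proof}
The generators have determinant 1. Since $J^2=iI_2$, we have
$$
  \beta^4=\gamma^2=-I,\qquad\gamma\beta\gamma^{-1}=\beta^{-1},\qquad
  \beta\alpha\beta^{-1}=\alpha^{-1},\qquad\gamma\alpha\gamma^{-1}=\alpha^4 .
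$$
So $\langle\beta,\gamma\rangle$ is a generalized quaternion group of order
16, and $G_1=\langle\alpha\rangle\rtimes\langle\beta,\gamma\rangle$. The
only involution is $-I$. Every element of odd prime order is a power of
$\alpha$, and it has no eigenvalue 1 because $\pm1$ and $\pm4$ are units
modulo 15. Thus no element of prime order fixes a nonzero vector, and the
action is free. The four eigenvalues of $\alpha$ are distinct and $G_1$
permutes the eigenlines transitively, so $U$ is irreducible.
\end{proof}

For each $m\geq2$, fix a prime $r>4m$ and let $C_r\leq\GL(U)$ be the group
of scalars of order $r$. Define
$$
  G_m=(G_1\times C_r)\wr\Sym_m\leq\GL(U^{\oplus m}).
$$
The group $G_1\times C_r$ also acts freely on $U\setminus\{0\}$, since each
of its elements of prime order lies in one of the two factors. For every
$m\geq1$, set
$$
  A_m=\Lambda(U^{\oplus m})\# G_m .
$$
Write $s_{jl}=v_j\ot v_l+v_l\ot v_j$, and define
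$\pi:\Gamma^2U\to\Lambda^2(U)$ by
\begin{equation}\label{pi}
  \pi(s_{12})=v_3v_4,\qquad\pi(s_{34})=v_1v_2,\qquad
  \pi(s_{jl})=0\ \text{ for all other }j\leq l .
\end{equation}

\begin{thm}\label{hh2}
For every $m\geq1$, the space $\HH^2(A_m)$ is one dimensional. It equals
$\HH^2(1)$ and is spanned by the sum of the copies of $\pi$ on the $m$
summands of $U^{\oplus m}$.
\end{thm}

\begin{proof}
We apply Theorem \ref{decomposition}, first with $m=1$. If $g\neq1$, then
$U^g=0$ and so $\HH^2(g)=0$. The remaining summand is
$$
  \HH^2(1)=\Hom_{G_1}\bigl(\Gamma^2U,\
  \CC\oplus\Lambda^2(U)\oplus\Lambda^4(U)\bigr).
$$
The element $\alpha$ multiplies both $s_{jl}$ and $v_jv_l$ by $\zeta^e$,
where $e$ is as follows:
$$
\begin{array}{c|cccccccccc}
 jl&12&34&13&24&14&23&11&22&33&44\\ \hline
 e&0&0&5&10&12&3&2&13&8&7
\end{array}
$$
On the $\alpha$-invariants, $\beta$ acts by
\begin{equation}\label{betaaction}
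  s_{12}\mapsto i\,s_{12},\qquad s_{34}\mapsto-i\,s_{34},\qquad
  v_1v_2\mapsto-i\,v_1v_2,\qquad v_3v_4\mapsto i\,v_3v_4 .
\end{equation}
In particular $\Gamma^2U$ has no invariants. It therefore has no nonzero
equivariant maps to the trivial modules $\CC$ and $\Lambda^4(U)$.

Let $\varphi:\Gamma^2U\to\Lambda^2(U)$ be equivariant. The table shows that
$\varphi(s_{jj})=0$, and that $\varphi(s_{jl})$ is a multiple of $v_jv_l$
for $jl\in\{13,24,14,23\}$. For each of these four pairs, one of $\gamma$
and $\beta\gamma$ interchanges the lines $\CC v_j$ and $\CC v_l$. That
element multiplies $s_{jl}$ and $v_jv_l$ by opposite scalars, so
$\varphi(s_{jl})=0$. By (\ref{betaaction}), we have
$\varphi(s_{12})=\lambda v_3v_4$ and $\varphi(s_{34})=\lambda'v_1v_2$ for
some scalars $\lambda,\lambda'$. Finally, $\gamma$ interchanges $s_{12}$
with $s_{34}$ and $v_1v_2$ with $v_3v_4$, so $\lambda=\lambda'$. The same
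formulas show that $\pi$ is equivariant. This proves the case $m=1$.

Now let $m\geq2$ and $V=U^{\oplus m}=U_1\oplus\cdots\oplus U_m$. Suppose
$g\neq1$. Each cycle of the permutation underlying $g$ determines a
$g$-stable sum $W$ of some of the $U_p$. Choose such a $W$ on which $g$ is
not the identity, and let $c$ be the codimension of $W^g$ in $W$. If the
cycle has length one, then $W^g=0$. Otherwise $\dim W\geq8$ and
$\dim W^g\leq4$. In both cases $c\geq4$.

Let $h\in Z(g)$ act by a primitive $r$-th root of unity $\xi$ on $W$ and
trivially on the other summands. Then $\chi_g(h)=\xi^c$. Consider a
monomial in $S^2((V^g)^*)\ot\Lambda(V^g)$ with $n'$ factors from $(W^g)^*$
and $j'$ factors from $W^g$. The element $h$ multiplies it by
$\xi^{j'-n'}$. This differs from $\chi_g(h)^{-1}$, because
$$
  0<c+j'-n'\leq4m<r .
$$
Hence $\HH^2(g)=0$.

For $g=1$, invariance under the scalars $C_r$ on $U_p$ forces each monomial
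of an invariant to have equally many factors from $U_p^*$ and from $U_p$.
An invariant is thus a sum of maps $\Gamma^2U_p\to\Lambda^2(U_p)$ and maps
from the symmetrized copy of $U_p\ot U_q$ to
$U_pU_q\subset\Lambda^2(V)$, where $p\neq q$. By Schur's lemma for
$G_1\times G_1$, a map of the second kind has the form
$u\ot u'+u'\ot u\mapsto\lambda uu'$. The transposition $(p,q)$ changes its
sign, so $\lambda=0$. The maps of the first kind are multiples of $\pi$,
and $\Sym_m$ forces the multiples to agree.
\end{proof}

\begin{remark}
Enlarging the group can enlarge the cohomology. For example,
$g=\diag(\xi,\xi^{-1},1,1)$ preserves $\pi$ for every root of unity $\xi$.
If $\xi^2\neq1$ and we adjoin $g$ to $G_1$, then $Z(g)$ consists of
matrices $\diag(t_1,t_2,t_3,t_4)$ with $t_1t_2=t_3t_4$. So $x_3x_4$ is a
nonzero element of $\HH^2(g)$. These classes are analogous to those found
for the diagonal elements of $G(r,r,n)$ in \cite{SheplerWitherspoon}. The
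generators (\ref{generators}) were chosen to avoid them.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigid skew group algebras}\label{rigid}

We can now answer the question of Gerstenhaber and Schack.

\begin{thm}\label{main}
For every $m\geq1$, the algebra $A_m$ is rigid and $\HH^2(A_m)\cong\CC$.
Its deformation ring is $\CC[s]/(s^2)$.
\end{thm}

The obstruction is already visible on the exterior algebra. Let
$\Lambda=\Lambda(U^{\oplus m})$. Let $\mu$ be an equivariant, degree
preserving cocycle on $\Lambda$ that restricts to the generator in Theorem
\ref{hh2}, as in Remark \ref{nocoboundaries}.

\begin{lemma}\label{obstruction}
There is no bilinear map $\nu:\Lambda\times\Lambda\to\Lambda$ for which
$$
  a*b=ab+t\mu(a,b)+t^2\nu(a,b)
$$
is associative over $\CC[t]/(t^3)$.
\end{lemma}

\begin{proof}
Associativity is equivalent to the equation
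\begin{equation}\label{secondorder}
  a\nu(b,c)-\nu(ab,c)+\nu(a,bc)-\nu(a,b)c
  =\mu(\mu(a,b),c)-\mu(a,\mu(b,c)).
\end{equation}
If it has a solution, the degree preserving component of that solution is
again a solution. So assume that $\nu$ preserves degree.

Write $[a,b]=a*b-b*a$ and $\{a,b\}=a*b+b*a$. Then
$$
  \{v_j,v_l\}=t\,\pi(s_{jl})+t^2\nu(s_{jl})\qquad(1\leq j,l\leq4),
$$
where $v_1,\ldots,v_4$ is the basis of the first copy of $U$. Elements of
degree 2 are central in $\Lambda$, so their multiples by $t^2$ are central
for $*$. By (\ref{pi}), it follows that $\{v_2,v_3\}$, $\{v_3,v_1\}$, and
$\{v_1,v_2\}-t\,v_3*v_4$ are central. Every associative algebra satisfies
$$
  [\{v_1,v_2\},v_3]+[\{v_2,v_3\},v_1]+[\{v_3,v_1\},v_2]=0 .
$$
Therefore
$$
  0=t\,[v_3*v_4,v_3]
   =t\,v_3*\{v_3,v_4\}-t\,\{v_3,v_3\}*v_4
   =t^2\,v_1v_2v_3,
$$
which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
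By Theorem \ref{hh2}, the ring $R_{A_m}$ is $\CC[[s]]$ or
$\CC[[s]]/(s^e)$ for some $e\geq2$. Suppose it is not $\CC[[s]]/(s^2)$.
Then every deformation of $A_m$ over $\CC[t]/(t^2)$ lifts to
$\CC[t]/(t^3)$. In particular, $A_m$ has a second order deformation whose
coefficient of $t$ is the cocycle (\ref{extendedcocycle}). Let $\mu_2$ be
its coefficient of $t^2$. Restrict $\mu_2$ to $\Lambda\times\Lambda$ and
compose with the projection of $A_m$ onto $\Lambda\overline1$. This
projection is a map of $\Lambda$-bimodules, so the result solves
(\ref{secondorder}), contrary to Lemma \ref{obstruction}. Thus
$R_{A_m}\cong\CC[s]/(s^2)$, and $A_m$ is rigid by Lemma \ref{rigidity}.
\end{proof}

\begin{cor}
There is a symmetric Hopf algebra of dimension $3840$ over $\CC$ that is
rigid as an algebra and has nonzero second Hochschild cohomology. The
closure of its orbit is an irreducible component of $\Alg_{3840}$ of
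multiplicity two.
\end{cor}

\begin{proof}
The algebra $A_1$ has dimension $16\cdot240$. Put $u=-I$. Each $A_m$ is a
Hopf algebra with $\Delta(\overline g)=\overline g\ot\overline g$ and
$\Delta(v)=v\ot1+\overline u\ot v$; these are the modified supergroup
algebras of \cite{AEG}.

Let $\tau$ be the linear form on $A_1$ that extracts the coefficient of
$v_1v_2v_3v_4\overline u$. Its pairing is nondegenerate, since the pairing
of $\Lambda(U)$ into its top degree is. The form $\tau$ is invariant under
conjugation by $G_1\leq{\rm SL}(U)$. For $v\in U$ and $a\in\Lambda^3(U)$, we
have $a\overline u\,v=-av\overline u=va\overline u$. So
$\tau(xy)=\tau(yx)$ when $x$ is a generator, and hence for all $x$. The
last statement follows from (\ref{localring}) and Lemma \ref{rigidity}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Algebras with a prescribed deformation ring}\label{configurations}

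From now on $k$ is an arbitrary field. Let $T$ be a finitely generated
commutative ring and $y:T\to k$ a homomorphism. Let $\widehat T_y$ be the
completion of $T\ot_\ZZ k$ at the kernel of the induced map to $k$. Local
$k$-algebra homomorphisms $\widehat T_y\to S$ are the same as ring
homomorphisms $T\to S$ lifting $y$.

\begin{thm}\label{triangular}
There is a finite dimensional $k$-algebra $B$, given by an acyclic quiver
with relations, such that $\rad^4B=0$, $\HH^1(B)=0$, and
$R_B\cong\widehat T_y$.
\end{thm}

We first encode $T$ by points and lines. A {\bf configuration} consists of
finite sets $\mathcal P$ and $\mathcal L$ of labels and an incidence
relation between them. A {\bf realization} $M$ over $S$ assigns a direct
summand $M_p\subset S^3$ of rank 1 to each $p\in\mathcal P$ and a direct
summand $M_\ell\subset S^3$ of rank 2 to each $\ell\in\mathcal L$. We
require $M_p\subset M_\ell$ whenever $p$ and $\ell$ are incident, and we
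impose no other conditions. The {\bf standard frame} consists of the points
$$
  P_0=(0:0:1),\quad P_1=(1:1:1),\quad H=(1:0:0),\quad N=(0:1:0).
$$
The next lemma is von Staudt's construction, in essentially the form used
in \cite{KapovichMillson}.

\begin{lemma}\label{staudt}
There is a configuration with a realization $M$ over $k$, in which four
labels are realized by the standard frame, with the following property. The
realizations over $S$ that lift $M$ and keep this frame standard are in
bijection, naturally in $S$, with the homomorphisms $T\to S$ lifting $y$.
\end{lemma}

\begin{proof}
Write each defining relation of $T$ as an equality of two polynomials with
nonnegative integer coefficients, and introduce a generator for each step
in evaluating them. This gives a presentation with generators
$X_0,\ldots,X_n$, the relations $X_0=0$ and $X_1=1$, and finitely many
relations of the form
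\begin{equation}\label{ternary}
  X_l=X_mX_j+X_h .
\end{equation}

Two points over $S$ with distinct reductions lie on a unique line, and two
lines with distinct reductions meet in a unique point. So we may adjoin a
label for such a join or meet, together with its two incidences, without
changing the set of lifts.

Begin with the frame and the lines $P_0P_1$ and $HN$. For each $j\geq2$,
adjoin a point $P_j$ incident with $P_0P_1$, realized over $k$ by
$(y(X_j):y(X_j):1)$. Its lifts are the points $(a_j:a_j:1)$, where
$a_j\in S$ is any lift of $y(X_j)$. Put $a_0=0$ and $a_1=1$. By joins and
meets, adjoin the points
$$
  Q_{jl}=P_jN\cap P_lH=(a_j:a_l:1),\qquad
  W_m=P_0Q_{1m}\cap HN=(1:a_m:0),
$$
and the lines $Q_{0h}W_m$. At each step the two given points or lines are
distinct over $k$, whatever the values $y(X_j)$ are. Finally, for each
relation (\ref{ternary}), declare $Q_{jl}$ to be incident with $Q_{0h}W_m$.
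This line has slope $a_m$ and intercept $a_h$, so the incidence holds
exactly when $a_l=a_ma_j+a_h$.
\end{proof}

Order the set $\Pi=\mathcal P\sqcup\mathcal L\sqcup\{\top\}$ by making
$\top$ the greatest element and putting $p<\ell$ for incident pairs. Given
a realization $M'$ over $S$, set $M'_\top=S^3$. We define an $S$-algebra
$B(M')$ with orthogonal idempotents $e_x$ ($x\in\Pi$) and $e_*$, whose sum
is 1. Its nonzero Peirce components are
$$
  e_wB(M')e_x=S\,u_{wx}\ \ (x\leq w),\qquad
  e_xB(M')e_*=M'_x,\qquad e_*B(M')e_*=S\,e_* .
$$
Here $u_{xx}=e_x$ and $u_{zw}u_{wx}=u_{zx}$, and left multiplication by
$u_{wx}$ is the inclusion $M'_x\subset M'_w$. Thus $B(M')$ is a one-point
extension (see \cite{Happel}) of the incidence algebra of $\Pi$.

\begin{proof}[Proof of Theorem \ref{triangular}]
Let $B=B(M)$, with $M$ as in Lemma \ref{staudt}. Its quiver is acyclic. The
longest possible chains have the form $*,p,\ell,\top$, so $\rad^4B=0$. We
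claim that $M'\mapsto B(M')$ is a bijection from the lifts of $M$ with
standard frame to $\Def_B(S)$. By Lemma \ref{staudt}, this will give
$R_B\cong\widehat T_y$.

Let $B'$ be a deformation of $B$ over $S$. Lift the idempotents to a
complete orthogonal set in $B'$. The Peirce components of $B'$ are free
$S$-modules lifting those of $B$. Choose a lift $u_x\in e_\top B'e_x$ of
$u_{\top x}$ for each $x\in\Pi$, with $u_\top=e_\top$. For $x\leq w$, left
multiplication by $u_w$ is an isomorphism $e_wB'e_x\to e_\top B'e_x$, since
it is one over $k$. Define $u_{wx}$ by $u_wu_{wx}=u_x$. Uniqueness gives
$u_{zw}u_{wx}=u_{zx}$.

Similarly, left multiplication by $u_x$ identifies $e_xB'e_*$ with a direct
summand $M'_x$ of the rank 3 module $e_\top B'e_*$. Under these
identifications the $u_{wx}$ act as inclusions. Choose a generator of
$M'_{P_1}$ that lifts $(1,1,1)$. Its components in $M'_H$, $M'_N$, and
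$M'_{P_0}$ form a basis that lifts the standard one and makes the frame
standard. So $B'\cong B(M')$, and our map is surjective.

Suppose next that $\phi:B(M')\to B(M'')$ is an isomorphism of deformations.
Any two lifts of the set of idempotents are conjugate by a unit that
reduces to 1, so we may assume that $\phi$ fixes the idempotents. The
submodule $M'_x\subset S^3$ is the product $e_\top B(M')e_xB(M')e_*$. Hence
$\phi$ induces an automorphism of $S^3$ carrying each $M'_x$ to $M''_x$. It
preserves the standard frame and is therefore scalar. Thus $M'=M''$, which
proves the claim.

Finally, let $\partial$ be a derivation of $B$. After subtracting an inner
derivation, we may assume that it kills the idempotents. It then multiplies
each $u_{\top x}$ by a scalar. After subtracting the commutator with a
linear combination of the $e_x$, we may assume that it kills each
$u_{\top x}$, and hence each $u_{wx}$. Now $\partial$ acts on
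$e_\top Be_*=k^3$ preserving every $M_x$, so it acts there by a scalar. It
acts by the same scalar on every $e_xBe_*$, and so it is a multiple of the
commutator with $e_*$. Therefore $\HH^1(B)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deformation rings of symmetric algebras}\label{trivialextensions}

We keep the notation of the last section.

\begin{thm}\label{symmetric}
There is a finite dimensional symmetric $k$-algebra $A$ such that
$R_A\cong\widehat T_y$.
\end{thm}

We will enlarge the algebra $B$ of Theorem \ref{triangular} twice. The
following lemma applies to both steps.

\begin{lemma}\label{comparison}
Let $B\subset A$ be a subalgebra that is a direct summand of $A$ as a
$B$-bimodule. Suppose $\mu\mapsto\widetilde\mu$ is a linear map from
bilinear products on $B$ to bilinear products on $A$ such that
$\widetilde\mu$ restricts to $\mu$. Suppose that, over every $S$, this map
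takes deformations of $B$ to deformations of $A$ and respects isomorphism.
Then the induced map $\HH^2(B)\to\HH^2(A)$ is injective. If it is also
surjective, then $R_A\cong R_B$.
\end{lemma}

\begin{proof}
Restricting a cochain to $B$ and projecting its values to $B$ defines a
map $\rho$ from the Hochschild complex of $A$ to that of $B$. Since
$\rho(\widetilde\mu)=\mu$, the first statement follows.

For the second, it suffices to show that $\Def_B\to\Def_A$ is smooth. Let
$S'\to S$ be a surjection with one dimensional kernel. Let $\mu$ be a
deformation of $B$ over $S$, and let $\nu$ be a deformation of $A$ over
$S'$ lifting $\widetilde\mu$. Choose a bilinear lift $\mu'$ of $\mu$. The
associator of $\widetilde{\mu'}$ is a coboundary, because $\nu$ exists.
Applying $\rho$ shows that the associator of $\mu'$ is a coboundary, so we
may choose $\mu'$ associative. Then $\nu-\widetilde{\mu'}$ is a 2-cocycle.
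By surjectivity, we can change $\mu'$ by a cocycle to make this difference
a coboundary. Now $\widetilde{\mu'}\cong\nu$, as required.
\end{proof}

For an algebra $E$, let $DE=\Hom_k(E,k)$ be the dual bimodule. The
{\bf trivial extension} $E\ltimes DE$ is the algebra $E\oplus DE$ in which
$DE$ is an ideal of square zero. It is symmetric, with form
$\tau(e,f)=f(1)$. Its Hochschild cohomology is studied in \cite{CMRS}. We
need only the following statement.

\begin{prop}\label{trivialextension}
Let $E$ be given by an acyclic quiver with relations. Suppose that
$\HH^1(E)=0$, that $\Ext^1_{E^e}(DE,E)=0$, and that there is no nonzero map
of left $E$-modules $DE\to E$. Then $R_{E\ltimes DE}\cong R_E$.
\end{prop}

\begin{proof}
Write $D=DE$ and $A=E\ltimes D$. Forming the trivial extension of a
deformed product satisfies the hypotheses of Lemma \ref{comparison}. So we
need only show that $\HH^2(E)\to\HH^2(A)$ is surjective. Grade $A$ by
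placing $E$ in degree 0 and $D$ in degree 1. Each 2-cocycle on $A$ is a sum
of homogeneous cocycles $\mu$ of degrees $1,0,-1,-2$, which we treat in
turn.

In degree 1, $\mu$ is a cocycle $E\times E\to D$. Its class lies in
$\HH^2(E,D)$, which is dual to the Hochschild homology $\HH_2(E)$. Compute
this homology with the normalized bar complex relative to the span of the
vertices. That complex is zero in positive degrees, since the quiver has no
oriented cycles. So $\mu$ is a coboundary.

In degree 0, the component $E\times E\to E$ is a cocycle on $E$. After
subtracting its image under Lemma \ref{comparison}, we may assume it is
zero. The remaining components $E\times D\to D$ and $D\times E\to D$ define
a self-extension of the bimodule $D$. By duality,
$\Ext^1_{E^e}(D,D)\cong\HH^1(E)=0$. So $\mu$ is the coboundary of a map
$D\to D$.

In degree $-1$, the components $E\times D\to E$ and $D\times E\to E$ define
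a bimodule extension of $D$ by $E$. It splits by hypothesis, so we can
remove these components with the coboundary of a map $D\to E$. The cocycle
condition then says that $\mu$ is a bimodule map $D\ot_ED\to D$. For each
$f\in D$, the right module endomorphism $\mu(f,-)$ of $D$ is left
multiplication by a unique element $\phi(f)\in E$. The map $\phi:D\to E$ is
left $E$-linear, so it is zero, and $\mu=0$.

In degree $-2$, $\mu$ is a map $D\times D\to E$. The cocycle condition
makes $\mu(-,f)$ left $E$-linear for each $f\in D$, so again $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symmetric}]
Let $C$ be the path algebra of the quiver
$\bullet\to\bullet\leftarrow\bullet$. As this quiver is a tree, we have
$\HH^0(C)=k$ and $\HH^n(C)=0$ for $n>0$ \cite{Happel}. The algebra $C$ is
hereditary, so the image of a module map $DC\to C$ is both injective and
projective. None of the three indecomposable projective $C$-modules is
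injective, and hence there is no nonzero module map $DC\to C$.

Let $B$ be as in Theorem \ref{triangular}, and put $E=B\ot C\ot C$. This
algebra is given by an acyclic quiver with relations. By the K\"unneth
formula, $\HH^n(E)\cong\HH^n(B)$ for all $n$. In particular
$\HH^1(E)=0$. Apply Lemma \ref{comparison} to the operation of tensoring
with $C\ot C$. The injective map $\HH^2(B)\to\HH^2(E)$ is bijective by a
dimension count, so $R_E\cong R_B$.

The K\"unneth formula also shows that there is no nonzero left module map
$DE\to E$. Moreover, it expresses $\Ext^1_{E^e}(DE,E)$ as a sum of triple
tensor products, each of which has a factor $\Hom_{C^e}(DC,C)=0$. Thus
Proposition \ref{trivialextension} applies, and $A=E\ltimes DE$ has
deformation ring $\widehat T_y$.
\end{proof}

For example, the choice $T=\ZZ[s]/(s^e)$ with $e\geq2$ gives a rigid
symmetric complex algebra with a nontrivial first order deformation that
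extends modulo $t^e$ but not modulo $t^{e+1}$. Over $\CC$, Theorem
\ref{symmetric} has a converse.

\begin{cor}\label{classification}
Let $R$ be a complete local Noetherian $\CC$-algebra with residue field
$\CC$.
\begin{itemize}
\item[(i)] The ring $R$ is the deformation ring of a finite dimensional
complex algebra if and only if $R\cong\widehat T_y$ for some finitely
generated commutative ring $T$ and some $y:T\to\CC$.
\item[(ii)] It is the deformation ring of a rigid finite dimensional
complex algebra if and only if it is Artinian and defined over
$\overline\QQ$.
\end{itemize}
In both cases the algebra may be chosen symmetric.
\end{cor}

\begin{proof}
One direction of (i) is Theorem \ref{symmetric}. For the other, let $A$
have dimension $d$. Its orbit in $\Alg_d$ is smooth of dimension $b$, and
its tangent spaces are the spaces of 2-coboundaries. Some $b$ of the
structure constants define a map from the orbit to $\CC^b$ that is \'etale
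on a nonempty open subset. The image of that subset is open, so it contains
a point $q\in\QQ^b$. Move $A$ within its orbit to a point of the \'etale
locus above $q$. The chosen structure constants, minus their values at $q$,
can then serve as the variables $z_1,\ldots,z_b$ in (\ref{localring}).
Hence $R_A$ is the completed local ring at $A$ of the fiber of $\Alg_d$
over $q$. This fiber is defined over $\QQ$, so an affine neighborhood of
$A$ in it has the form $\Spec(T\ot_\ZZ\CC)$ with $T$ finitely generated.

For (ii), we use Lemma \ref{rigidity}. If $\widehat T_y$ is Artinian, then
$y$ is an isolated point of $\Spec(T\ot_\ZZ\CC)$. Such a point and its
local ring are defined over $\overline\QQ$. Conversely, suppose that $R$ is
Artinian and $R=R_0\ot_K\CC$ for a number field $K\subset\CC$. Choose a
finitely generated subring $T\subset R_0$ with $T\ot_\ZZ\QQ=R_0$. Then
$T\ot_\ZZ\CC$ is the product of the base changes of $R_0$ along the
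embeddings $K\to\CC$. One of the factors is $R$, so $R\cong\widehat T_y$
for a suitable $y$, and Theorem \ref{symmetric} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
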